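\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Is the survival threshold of the contact process local?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical infection rate of the contact process is
continuous under local convergence of infinite vertex transitive
graphs. Thus the analogue of Schramm's locality conjecture holds for
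this model, with no assumption on the geometry. On finite transitive
graphs, the extinction time changes from logarithmic to almost
exponential at the critical rate of the local limit.
\end{abstract}

\maketitle

\section{Introduction}
In the contact process on a graph $G=(V,E)$, an infected vertex
recovers at rate $1$ and infects each neighbor at rate $\lambda$.
Write $\xi^A_t$ for the infected set at time $t$ when the initial set
is $A$. For an infinite graph with a distinguished vertex $o$, put
$$\lambda_c(G)=\inf\Big\{\lambda:\ \prob_\lambda\big(\xi^o_t\ne\emptyset
\hbox{ for all }t\big)>0\Big\}\,.$$
Can $\lambda_c$ be estimated from a large ball of $G$, or can a change
far away move it by a definite amount? We show that for transitive
graphs a large ball always suffices.

All our graphs are simple, connected and locally finite. Transitive
graphs $G_n$ {\em converge} to $G$ if, for each $r$, the rooted balls of
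radius $r$ in $G_n$ and in $G$ are isomorphic for all large $n$.

\begin{theorem}\label{local}
If $G_n$ are infinite transitive graphs which converge to a transitive
graph $G$, then $\lambda_c(G_n)\to\lambda_c(G)$.
\end{theorem}

For example, the critical rate of an infinite $d$-regular transitive
graph of large girth, amenable or not, is close to that of the
$d$-regular tree. The graphs $G_n$ may also be one dimensional, a case
which has to be excluded for percolation.

The corresponding statement for bond percolation was conjectured by
Schramm. It appeared in the paper of Benjamini, Nachmias and Peres
\cite{BNP}, who treated non-amenable graphs of large girth. After
progress in \cite{MT,H1,CMT}, it was proved by Easo and Hutchcroft
\cite{EH}; see \cite{TN} for site percolation. These later proofs glue
connections without regard to their direction, which cannot be done
with infection paths. For the contact process, the inequality
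$\liminf\lambda_c(G_n)\ge\lambda_c(G)$ follows quickly from the
sharpness theorem of Aizenman and Jung \cite{AJ}. The content of Theorem
\ref{local} is the opposite inequality. It follows from the block
construction of Bezuidenhout and Grimmett \cite{BG} for sequences such
as $\Z^k\times(\Z/n\Z)^{d-k}$, but we know of no earlier result for
general Cayley graphs.

The same method locates the transition on finite graphs. For a finite
graph let $\zeta$ be the extinction time when all vertices are initially
infected.

\begin{theorem}\label{finite}
Let $G_n$ be finite transitive graphs which converge to an infinite
transitive graph $G$. If $\lambda<\lambda_c(G)$, then for some
$C<\infty$,
$$\prob_\lambda\Big(\zeta(G_n)\le C\log|G_n|\Big)\to1
\quad\hbox{as }n\to\infty\,.$$
If $\lambda>\lambda_c(G)$, then
$$\prob_\lambda\Big(\zeta(G_n)\ge
\exp\big(|G_n|/(\log|G_n|)^{220}\big)\Big)\to1
\quad\hbox{as }n\to\infty\,.$$
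\end{theorem}

Such a dichotomy, with a fully exponential lower bound, is known for
boxes in $\Z^d$ (see \cite{M} and \cite[Part I]{L}) and for random
regular graphs \cite{LS,MV}. The lower bounds known for general graphs
\cite{MMVY,SV} require $\lambda>\lambda_c(\Z)$.

\subsection{Further discussion.}
Our starting point is the method of \cite{BNP}. There, a lower bound on
the bottom of the spectrum shows that a random walk escapes from
whatever set an exploration has produced. Each escape adds a large fresh
piece to the cluster, and a small increase of the parameter
(sprinkling) pays for the construction.

On an amenable graph the bottom of the spectrum is zero. We therefore
use a walk whose single step is an entire outbreak, stopped when it
reaches size $K$. On sets of size $YK$ this walk has bottom of spectrum
of order at least $Y^{-2}$, {\em uniformly in $K$ and in the graph}
(Lemma \ref{escape}). Hence the infection visits many more than $K$
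vertices, and sprinkling turns a large visited set into a large
population. Because the estimate is uniform in $K$, an induction on
scales can start from the mere fact that the process on $G$ survives.

Several other ideas are borrowed. Hitting probabilities of random sets
were used as test functions by Holley and Liggett \cite{HL} and by Swart
\cite{S1}. The exponential transformation in Lemma \ref{sprinkle} is a
time dependent version of the one in \cite{S2}. The proof of Lemma
\ref{escape} averages over automorphisms as Babai and Szegedy \cite{BS}
do. For non-unimodular graphs we follow Hutchcroft \cite{H1,H2} in
studying the probability of climbing to a given height.

We do not decide whether the critical process dies out, and we do not
consider the threshold for local survival. We expect that the logarithms
in the second part of Theorem \ref{finite} can be removed.

\section{Uniform escape time}
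We use the following facts from \cite[Section 8.2]{LP}. A transitive
graph carries a positive function $w$ with $w(o)=1$ and
$w(y)/w(x)=|{\rm Stab}_y\,x|/|{\rm Stab}_x\,y|$. Every
$F:V^2\to[0,\infty]$ which is {\em invariant} under the diagonal action
of ${\rm Aut}(G)$ satisfies the mass transport principle
\begin{equation}\label{mtp}
\sum_yF(o,y)=\sum_yF(y,o)\,w(y)\,.
\end{equation}
The graph is {\em unimodular} if $w\equiv1$. This is the case for Cayley
graphs and for finite transitive graphs. The group ${\rm Aut}(G)$ then
has a left and right invariant Haar measure which gives mass $1$ to
every set $\{\phi:\phi x=y\}$. By (\ref{mtp}), invariant stochastic
matrices on a unimodular graph are doubly stochastic.

Let $N[y]$ consist of $y$ and its neighbors, and let $W(y,\cdot)$ be the
uniform distribution on $N[y]$.

\begin{lemma}\label{escape}
Let $G$ be a unimodular transitive graph of degree $d$. Let $a$ and $p$
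be invariant stochastic matrices such that, entry by entry,
$$a\le1/K\qquad\hbox{and}\qquad\theta\,aW\le p\le b/K\,,$$
where $\theta>0$. Let $Y\ge1$ satisfy $|V|>2YK$, and let $|Z|\le YK$.
Then every $f$ supported in $Z$ satisfies
\begin{equation}\label{bottom}
\langle f,(I-p)f\rangle\ge\lambda_1\langle f,f\rangle\,,\qquad
\lambda_1=\frac{\theta}{6400(d+1)Y^2}\,.
\end{equation}
Moreover, from any starting point, the chain with transition matrix $p$
leaves $Z$ in expected time at most $1+\sqrt{bY}/\lambda_1$.
\end{lemma}

\begin{proof}
Since $p$ is doubly stochastic, the left side of (\ref{bottom}) equals
$\EE=\frac12\sum_{x,z}p(x,z)(f(x)-f(z))^2$. We may thus assume that
$f\ge0$ and $\langle f,f\rangle=1$. Define an invariant pseudometric by
$$D(x,y)^2=\int\big(f(\phi x)-f(\phi y)\big)^2\,d\phi\,.$$
We have $D^2\le2$, and
$$\sum_yp(o,y)D(o,y)^2=2\EE\,,\qquad
\sum_y\Big(1-\frac{D(o,y)^2}2\Big)=\Big(\sum_yf(y)\Big)^2\le|Z|\,.$$
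By the second formula, a closed $D$-ball of radius $1$ has at most $2YK$
vertices.

Take any $\rho>0$ with $\rho^2\ge4(d+1)\EE/\theta$. By the first
formula,
$$\sum_ya(o,y)\max_{z\in N[y]}D(o,z)^2\le\rho^2/2\,.$$
The vertices $y$ for which this maximum is at most $\rho^2$ therefore
carry at least half of the mass of $a(o,\cdot)$, so there are at least
$K/2$ of them. By transitivity, every closed $D$-ball of radius $\rho$
has at least $K/2$ vertices, and every edge has $D$-length at most
$2\rho$.

Since $|V|>2YK$, some path leads from $o$ to a vertex at $D$-distance
more than $1$. Suppose that $\rho\le1/6$. For each integer
$0\le j\le1/(10\rho)$, the path contains a vertex $x_j$ with
$D(o,x_j)\in[5j\rho,5j\rho+2\rho]$. The balls of radius $\rho$ around
the $x_j$ are disjoint and lie in the unit ball around $o$. Hence
$K/(20\rho)\le2YK$, that is, $\rho\ge1/(40Y)$. This also holds when
$\rho>1/6$, and (\ref{bottom}) follows.

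Let $p_Z$ be the restriction of $p$ to $Z$. By (\ref{bottom}), the
matrix $I-p_Z$ has an inverse of norm at most $1/\lambda_1$. The
expected exit time from $x$ is at most
$1+\langle p(x,\cdot),(I-p_Z)^{-1}\one_Z\rangle$. We conclude by
Cauchy--Schwarz, since $\|p(x,\cdot)\|_2^2\le b/K$.
\end{proof}

\section{Sprinkling}
We construct all processes from the graphical representation, with
recovery marks at rate $1$ and arrows at rate $\lambda$; see
\cite[Part I]{L}. The process is monotone in both rates, additive
($\xi_t^{A\cup B}=\xi_t^A\cup\xi_t^B$) and self-dual:
$$\prob(\xi^A_t\cap B\ne\emptyset)=\prob(\xi^B_t\cap A\ne\emptyset)\,.$$
Write $R_t=\bigcup_{u\le t}\xi^o_u$. On a graph of degree $d$, the size
$|R_t|$ is dominated by a Yule process, so $\E|R_t|\le e^{\lambda dt}$.
The generator is $\LL=\lambda\DD^+-\DD^-$, where for finite $S$,
\begin{align*}
\DD^+f(S)&=\sum_{x\in S}\sum_{y\sim x}\big(f(S\cup\{y\})-f(S)\big)\,,\\
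\DD^-f(S)&=\sum_{x\in S}\big(f(S)-f(S\setminus\{x\})\big)\,.
\end{align*}
We call the summands the {\em increments} of $f$, and we denote the
semigroup by $P_t$.

For $\eps>0$, the {\em sprinkled process} has generator
$\LL'=e^\eps\lambda\DD^+-e^{-\eps}\DD^-$. We use $\prob'$, $\E'$ and
$P_t'$ for it. It dominates the original process, and at time $t$ it is
the contact process with infection rate $e^{2\eps}\lambda$ at time
$e^{-\eps}t$.

A {\em pruning} is a family of processes $(B^x_t)_{t\ge0}$, $x\in V$,
whose laws are compatible with the automorphisms of $G$. The process
$B^x$ starts from $\{x\}$ and follows the graphical representation,
except that at a locally finite set of stopping times it is replaced by
a subset of itself. This subset may depend on the past and on
independent randomness. We write $B_t=B^o_t$ and
$$H_t(S)=\sum_x\prob(B^x_t\cap S\ne\emptyset)\,,$$
so that $H_0(S)=|S|$. The increment $H_t(S\cup\{y\})-H_t(S)$ lies in
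$[0,H_t(\{y\})]$ and decreases as $S$ grows. The set $B^x_{t+u}$ is
contained in the contact process started from $B^x_t$ at time $t$, so
duality gives
\begin{equation}\label{sub}
H_{t+u}\le P_uH_t\,.
\end{equation}
If $G$ is unimodular, then (\ref{mtp}) and the inequality
$\one\{B\cap S\neq\emptyset\}\ge|B\cap S|/|B|$, valid for nonempty $B$,
give
\begin{equation}\label{mass}
H_t(\{y\})=\E|B_t|\,,\qquad H_t(S)\ge|S|\,\prob(B_t\ne\emptyset)\,.
\end{equation}

\begin{lemma}\label{sprinkle}
Consider a pruning on a transitive graph, with $H_t(\{y\})\le b$ for all
$y$ and all $t\le T$. Put $\alpha=\eps/(2b)$. Then for every finite $S$,
$$\E'\exp\big(-\alpha|\xi^S_T|\big)\le\exp\big(-\alpha H_T(S)\big)\,.$$
\end{lemma}

\begin{proof}
Choose $u$ such that $T/u$ is an integer and $e^{\lambda du}\le2$. Fix
$t\le T-u$. For $0\le v\le u$ put $f_v=P_vH_t$ and
$\Phi_v=\exp(-\alpha f_v)$. By additivity, the increments of $f_v$ lie
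in $[0,2b]$. For $0\le z\le\eps$ we have $e^\eps(1-e^{-z})\ge z$ and
$e^{-\eps}(e^z-1)\le z$. Applying this to each increment gives
$$\LL'\Phi_v\le-\alpha\Phi_v\,\LL f_v=\partial_v\Phi_v\,.$$
Thus $\Phi_{u-v}(\xi_v)$ is a bounded supermartingale under $\prob'$.
With (\ref{sub}), this yields
$P'_ue^{-\alpha H_t}\le\Phi_u\le e^{-\alpha H_{t+u}}$. Now iterate
$T/u$ times.
\end{proof}

As in \cite{S2}, this gives a short proof of the theorem of \cite{AJ},
which we will need.

\begin{corollary}[Aizenman, Jung \cite{AJ}]\label{sharp}
Let $G$ be infinite and transitive, and let $\lambda<\lambda_c(G)$. Then
$\E|\xi^o_t|<1$ for some $t$, and
$\chi(\lambda)=\int_0^\infty\E|\xi_t^o|\,dt$ is finite.
\end{corollary}

\begin{proof}
The function $g(t)=\E|\xi^o_t|$ is continuous and submultiplicative, so
it suffices to prove the first claim. Suppose that $g\ge1$ everywhere.
Whether or not $g$ is bounded, there are $c>0$ and arbitrarily large $T$
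with $g(T)\ge c\max_{t\le T}g(t)$. Take $B^x=\xi^x$, for which
$H_t(\{y\})=g(t)$ by duality. Lemma \ref{sprinkle} gives
$\prob'(\xi_T^o=\emptyset)\le e^{-c\eps/2}$ for these $T$. Hence
$e^{2\eps}\lambda\ge\lambda_c$ for every $\eps>0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{local}}
Fix the degree $d$ and a number $\Lambda$. All infection rates below lie
in $[1/d,\Lambda]$; recall that $\lambda_c\ge1/d$ by comparison with a
branching process. Unless stated otherwise, the constants $c,C$ and the
meaning of ``$m$ is large'' depend only on $d$ and $\Lambda$. Let
$\sigma_K$ be the first time at which $|\xi^o_t|\ge K$.

\begin{definition}
Let $m$ and $K$ be positive integers and let $s\ge1$. A transitive graph
is $(\lambda,m,K,s)$-{\bf good} with error $\eta$ if:
\begin{enumerate}
\item[(A)] $\prob_\lambda(\sigma_K\le s)\ge1/(2m)$;
\item[(B)] every set of $K$ vertices contains a {\em seed}, that is, a
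set $S$ with $|S|\le m$ and
$\prob_\lambda(\xi^S_{m^5s}=\emptyset)\le\eta$.
\end{enumerate}
When the error is not mentioned, it is $\eta=e^{-\sqrt m}$.
\end{definition}

By (A), a process which is alive at time $t$ has conditional probability
at least $1/(2m)$ of having size at least $K$ at some time in $[t,t+s]$.
The probability that it stays alive through $m^2$ consecutive such
intervals without doing so is at most $e^{-m/2}$. Hence, if $S$ contains
a seed and $\eta\ge m^3e^{-m/2}$, then with probability at least
$1-2\eta$,
\begin{equation}\label{regen}
\max\big\{|\xi^S_t|:\ im^2s\le t\le(i+1)m^2s\big\}\ge K
\quad\hbox{for all }0\le i<m^3.
\end{equation}

\subsection{The exploration.}
We first show that the infection visits many more than $K$ vertices in a
time which does not depend on $K$ other than through $s$.

\begin{lemma}\label{range}
Let $G$ be unimodular and $(\lambda,m,K,s)$-good, with $m$ large. Let
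$Y$ be an integer with $m^6\le Y\le\exp(2m^{1/3})$ and $|V|>4YK$. Then
$$\prob\big(|R_{Y^5s}|\ge YK\big)\ge1/(4m)\,.$$
\end{lemma}

\begin{proof}
A {\em trial} is the process started from one vertex at some stopping
time. It {\em succeeds} if it reaches size $K$ within time $s$, and its
{\em outcome} is then the first set of size $K$ that it reaches. An
unsuccessful trial ends after time $s$. Condition on the success of the
trial from $X_0=o$ at time $0$, and call its outcome $A_0$.

Suppose that a trial from $X_i$ has just succeeded with outcome $A_i$.
We reset the clock, follow the process started from $A_i$, and make
trials inside it until one succeeds, as follows. Choose $y$ uniformly in
$A_i$ and $z$ uniformly in $N[y]$. If $z$ is infected at time $1$, start
a trial from it. From time $1+s$ on, make at most $m^2$ further trials,
none of them beginning after time $3m^4s$. Each begins as soon as the
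previous one has ended and the process has size at least $K$, and it
starts from a uniformly chosen infected vertex. Let $X_{i+1}$ be the
starting vertex of the first successful trial, and let $A_{i+1}$ be its
outcome.

If no trial succeeds, we say that the step {\em breaks down}. On the
event (\ref{regen}) each wait lasts at most $2m^2s$, so there is time
for all the trials. A breakdown thus has conditional probability at most
$2\eta+e^{-m/2}\le3\eta$. After a breakdown we choose $X_{i+1}$
uniformly in $A_i$, and we continue with an independent graphical
representation conditioned on the success of the trial from $X_{i+1}$.
Up to the first breakdown, all the sets $A_i$ are visited by $\xi^o$,
and each step takes time at most $4m^4s$.

A trial is independent of everything that precedes it. Therefore, given
$X_0,A_0,\dots,A_{i-1},X_i$, the law of $(A_i,X_{i+1})$ depends only on
$X_i$, and it does so invariantly. Let $p$ be the transition matrix of
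$(X_i)$, and put
$$a(x,y)=K^{-1}\prob(y\in A_i\mid X_i=x)\,.$$
The trial at time $1$ shows that $p\ge(c/m)\,aW$. There are at most
$m^2+2$ candidates for $X_{i+1}$, and each equals a given vertex with
probability at most $1/K$. Hence $p\le2m^2/K$.

We divide the exploration into phases. Suppose that a phase begins at
step $i$, and that the explored set $Z=A_0\cup\dots\cup A_{i-1}$ has
fewer than $YK$ vertices. Put
$$Z^+=\Big\{x:\sum_{y\in Z}a(x,y)\ge1/2\Big\}\,.$$
Since $a$ is doubly stochastic, $|Z^+|\le2YK$. The phase ends with the
first $j\ge i$ such that $X_j\notin Z^+$. By Lemma \ref{escape}, its
conditional expected length is at most $Cm^2Y^{5/2}$. Given the history
up to $X_j$, the variable $|A_j\setminus Z|$ is at most $K$ and has mean
at least $K/2$. It is therefore at least $K/4$ with probability at least
$1/3$.

It follows that the expected number of phases needed to explore $YK$
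vertices is at most $12Y$. The expected number of steps is then at most
$Cm^2Y^{7/2}\le Y^4/4$. So with probability at least
$3/4-3\eta Y^4\ge1/2$, we explore $YK$ vertices within $Y^4$ steps and
without a breakdown. This takes time at most $s+4m^4Y^4s\le Y^5s$.
Finally, the event on which we conditioned has probability at least
$1/(2m)$.
\end{proof}

\subsection{Passing to the next scale.}
Let $G$ be $(\lambda,m,K,s)$-good. If $s\le\exp(m^{1/3})$, put $K^*=K$
and $s_0=1/(2m\Lambda d)$. Otherwise, let $K^*$ be the largest value of
$K$ for which (A) holds, and put $s_0=s$. In both cases $G$ is
$(\lambda,m,K^*,s)$-good, and for large $m$,
\begin{equation}\label{star}
K^*\le2me^{\Lambda ds},\qquad
\prob(\sigma_{K^*+1}\le s_0)\le\frac1{2m},\qquad
1\le\frac s{s_0}\le\exp(2m^{1/3})\,.
\end{equation}

\begin{lemma}\label{prune}
Let $G$ be $(\lambda,m,K,s)$-good, with $m$ large, and put
$T=\exp(m^{2/5})s$. There is a pruning such that $|B_t|\le mK^*$ for all
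$t$ and $\prob(B_T\ne\emptyset)\ge1/(4m)$.
\end{lemma}

\begin{proof}
Run the process until it has size $K^*$. This happens with probability
at least $1/(2m)$. From then on we proceed in cycles. A cycle begins by
replacing the current set with a uniformly chosen seed contained in it.
The cycle is completed as soon as the size exceeds $mK^*$, or the size
is at least $K^*$ and the cycle has lasted at least $s_0$.

By (\ref{regen}), a cycle is completed with conditional probability at
least $1-2\eta$. If it is completed in less than time $s_0$, then the
process from one of the vertices of the seed has exceeded size $K^*$ in
that time. By (\ref{star}), this has conditional probability at most
$1/2$. Let $k=\lceil4T/s_0\rceil$. By the Azuma--Hoeffding inequality,
with probability at least $1-2\eta k-e^{-k/8}\ge1/2$, the first $k$
cycles are completed and at least $k/4$ of them last at least $s_0$. On
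this event $B_T\neq\emptyset$.
\end{proof}

\begin{proposition}\label{step}
Let $G$ be unimodular and $(\lambda,m,K,s)$-good, with $m$ large. Let
$M$ be an integer with $m^6\le M\le\exp(m^{1/3})$ and $|V|\ge m^6MK^*$.
Put
$$K'=2mMK^*,\qquad s'=e^{-1/m}M^{10}s\,.$$
Then $G$ is $(e^{2/m}\lambda,M,K',s')$-good with error
$\exp(-M/m^3)$, which is at most $e^{-\sqrt M}$.
\end{proposition}

\begin{proof}
We may assume that $K=K^*$. Take $\eps=1/m$, and let $B$ and $T$ be as
in Lemma \ref{prune}. Note that $T\ge M^{15}s$. By the time change
described in Section 3, it suffices to prove that
\begin{equation}\label{goalA}
\prob'(\sigma_{K'}\le M^{10}s)\ge1/(2M)\,,
\end{equation}
and that every set of $K'$ vertices contains a set $A$ with
\begin{equation}\label{goalB}
|A|=M\,,\qquad\prob'(\xi^A_T=\emptyset)\le\exp(-M/m^3)\,.
\end{equation}

\smallskip\noindent{\em Proof of (\ref{goalA}).}
Put $Y=m^5M$, $t_1=Y^5s$ and $t_2=4mt_1$. Then $t_1+t_2\le M^{10}s$.
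Define
$$h(S)=\frac1{t_2}\int_0^{t_2}H_t(S)\,dt\,.$$
By (\ref{mass}), we have $h(S)\ge|S|/(4m)$, and the increments of $h$
are at most $mK$. By (\ref{sub}),
$$P_uh(S)-h(S)\ge-\frac1{t_2}\int_0^uH_t(S)\,dt
\ge-\frac u{t_2}e^{\lambda du}|S|\,.$$
Letting $u\to0$ gives $\LL h\ge-h/t_1$. Since $h$ is increasing,
\begin{equation}\label{drift}
\LL'h\ge\eps\lambda\DD^+h-h/t_1\,.
\end{equation}

Run the sprinkled process from $o$. Let $\tau$ be the minimum of $t_1$
and the first time at which $h(\xi_t)\ge2K'$. Then $h(\xi_\tau)\le3K'$,
and the size of the process is bounded up to time $\tau$. Dynkin's
formula and (\ref{drift}) give
$$\eps\lambda\,\E'\int_0^\tau\DD^+h(\xi_t)\,dt\le5K'\,.$$
Since $\xi_t\subset R_t$, an infection raises $h(R_t)$ by no more than
it raises $h(\xi_t)$. Consequently
$$\frac{\E'|R_\tau|}{4m}\le\E'h(R_\tau)
\le mK+e^\eps\lambda\,\E'\int_0^\tau\DD^+h(\xi_t)\,dt\le11mK'\,.$$
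By Markov's inequality, $\prob'(|R_\tau|\ge YK)\le88/m^2\le1/(8m)$. On
the other hand, Lemma \ref{range} and monotonicity give
$\prob'(|R_{t_1}|\ge YK)\ge1/(4m)$. Hence $\prob'(\tau<t_1)\ge1/(8m)$.

If $\tau<t_1$, then the set $S=\xi_\tau$ satisfies $H_t(S)\ge2K'$ for
some $t\le t_2$. Lemma \ref{sprinkle} with $b=mK$ gives
$$\prob'(|\xi^S_t|<K')\le\exp\Big(-\frac{K'}{2m^2K}\Big)
=e^{-M/m}\le\frac12\,.$$
By the strong Markov property, the probability in (\ref{goalA}) is at
least $1/(16m)\ge1/(2M)$.

\smallskip\noindent{\em Proof of (\ref{goalB}).}
Let $b=\sup_{t\le T}\E|B_t|$, and choose $t_*\le T$ with
$\E|B_{t_*}|\ge b/2$. Define a new pruning $\widetilde B$ which follows
$B$ until time $T$, keeps one uniformly chosen vertex if there is one,
and then follows a fresh copy of $B$ from that vertex. Its size is at
most $mK$, its mean size is at most $b$ up to time $T+t_*$, and
$$\beta:=\E|\widetilde B_{T+t_*}|\ge b/(8m)\,.$$
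Let $H$ be the function $H_{T+t_*}$ of this pruning. By (\ref{mass}),
$H(\{y\})=\beta$. If $|A|<M$, then
\begin{align*}
\sum_y\Big(\beta-\big(H(A\cup\{y\})-H(A)\big)\Big)
&=\sum_x\E\Big[|\widetilde B^x_{T+t_*}|\,;\,
\widetilde B^x_{T+t_*}\cap A\ne\emptyset\Big]\\
&\le mK\,H(A)<mKM\beta\,.
\end{align*}
The summands on the left are nonnegative. Thus fewer than $K'$ vertices
$y$ satisfy $H(A\cup\{y\})-H(A)<\beta/2$. Inside any set of $K'$
vertices we can therefore choose $M$ vertices one at a time so that the
resulting set $A$ has $H(A)\ge M\beta/2$. By Lemma \ref{sprinkle},
$$\prob'(\xi^A_T=\emptyset)\le\prob'(\xi^A_{T+t_*}=\emptyset)
\le\exp\Big(-\frac{M\beta}{4mb}\Big)\le\exp\Big(-\frac M{32m^2}\Big)\,,$$
which implies (\ref{goalB}).
\end{proof}

The next lemma starts the induction. We will use repeatedly that if
$G_n$ converges to $G$, then the law of $\xi^o$ on a bounded time
interval converges, and so does $\E|\xi^o_t|$. Both facts follow from
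the domination by a Yule process.

\begin{lemma}\label{start}
Let $G_n$ be transitive graphs, finite or infinite, which converge to an
infinite transitive graph $G$, and let $\lambda>\lambda_c(G)$. For every
$m$ which is large enough in terms of $G$ and $\lambda$, there are $K$
and $s$ such that $G_n$ is $(\lambda,m,K,s)$-good for all large $n$.
\end{lemma}

\begin{proof}
Let $\theta>0$ be the survival probability on $G$, and let $m>1/\theta$.
Choose $u$ so that, on $G$, the probability that $\xi^o$ dies at a
finite time larger than $u$ is less than $e^{-m}$. Choose $r$ so that
the probability that it leaves the ball of radius $r$ by time $u$ is
less than $e^{-m}$. Put $K=md^{2r+1}$. A process which survives reaches
size $K$ almost surely, so $\prob(\sigma_K\le s)>\theta/2$ on $G$ for
some $s\ge1$. Hence (A) holds on $G_n$ for large $n$.

Any $K$ vertices of $G_n$ include $m$ vertices at mutual distances
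larger than $2r$. For each of them, consider the event that its process
dies by time $u$ without leaving the ball of radius $r$ around it. These
events are independent, and for large $n$ each has probability at most
$1-\theta$. So, for large $n$, the probability that all $m$ processes
are dead at time $m^5s$ is at most
$(1-\theta)^m+2me^{-m}\le e^{-\sqrt m}$. This is (B).
\end{proof}

\subsection{Non-unimodular graphs.}
Here a single scale is enough.

\begin{proposition}\label{nonuni}
For all $\theta,\delta>0$ there is $T=T(d,\theta,\delta)$ with the
following property. If $G$ is a non-unimodular transitive graph of
degree $d$, $\lambda\ge1/d$ and
$\prob_\lambda(\xi^o_T\ne\emptyset)\ge\theta$, then
$\lambda_c(G)\le(1+\delta)\lambda$.
\end{proposition}

\begin{proof}
Suppose that $\mu=(1+\delta)\lambda$ is less than $\lambda_c(G)$. Call
$\log w(x)$ the {\em height} of $x$. Height differences are invariant.
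Along an edge, $w$ changes by a ratio of two integers in $[1,d]$. Since
$w$ is not constant, every vertex has a neighbor which is higher by at
least $1/d$. For $j>0$, let $U_\lambda(j)$ be the probability that
$\xi^o$ ever contains a vertex of height at least $j$.

\smallskip\noindent{\em An upper bound on $U_\lambda$.}
By duality and (\ref{mtp}), $\E\sum_{y\in\xi^o_t}w(y)=\E|\xi^o_t|$. A
newly infected vertex stays infected for a time of mean $1$, so
$e^jU_\mu(j)\le\chi(\mu)$. This is finite by Corollary \ref{sharp}. The
strong Markov property gives $U_\mu(kj)\ge U_\mu(j)^k$, and letting
$k\to\infty$ we obtain $U_\mu(j)\le e^{-j}$.

We improve this at rate $\lambda$, in analogy with
\cite[Theorem 2.38]{G}. Choose $\gamma\in(0,1)$ with
$(1+\delta)\gamma(d+2)^{\gamma-1}\ge1$. Let $f(S)$ be the probability
that $\xi^S$ ever reaches height $j$ at rate $\lambda$. If $S$ is
nonempty and lies below height $j$, then $\lambda\DD^+f(S)=\DD^-f(S)$.
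A neighbor $y$ of $S$ becomes infected with probability at least
$\lambda/(1+\lambda)\ge1/(d+1)$, so
$$f(S\cup\{y\})-f(S)\le f(\{y\})\le(d+1)f(S)\,.$$
We have $(1+z)^\gamma-1\ge\gamma(d+2)^{\gamma-1}z$ for $z\in[0,d+1]$,
and $1-(1-z)^\gamma\le z$ for $z\in[0,1]$. It follows that
$\mu\DD^+(f^\gamma)\ge\DD^-(f^\gamma)$ at such $S$. So at rate $\mu$,
the process $f(\xi_t)^\gamma$ is a submartingale until height $j$ is
reached. Since $\xi$ dies out at this rate, we get
$U_\lambda(j)^\gamma\le U_\mu(j)$. Thus
\begin{equation}\label{up}
U_\lambda(j)\le e^{-j/\gamma}\,.
\end{equation}

\smallskip\noindent{\em The process descends.}
From now on the rate is $\lambda$. Choose an integer $J_0\ge2$ such that
\begin{equation}\label{J0}
e^{-J/\gamma}<\theta e^{-J-1}/(4J^2)\qquad\hbox{for all }J\ge J_0\,,
\end{equation}
and choose $j>0$ with $e^{-j}\le\theta/4$. Whenever the process contains
a vertex of height at least $-J_0$, it reaches height $j$ within one
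unit of time with conditional probability at least some
$c_1=c_1(d,j,J_0)>0$. The expected number of integer times at which it
contains such a vertex, before first reaching height $j$, is thus at
most $1/c_1$. Take $T=\lceil4/(c_1\theta)\rceil$. By (\ref{up}) and
averaging, there is an integer $s\in[1,T]$ such that, with probability
at least $\theta/2$, the set $\xi^o_s$ is nonempty and lies below height
$-J_0$.

Hence there are integers $r$ and $J\ge J_0$ for which the following
event has probability at least $\theta/(4J^2)$: the process stays in the
ball of radius $r$ up to time $s$, and the greatest height in $\xi^o_s$
belongs to $[-J-1,-J)$.

\smallskip\noindent{\em A lower bound on $U_\lambda$.}
For a vertex $x$ and an integer $i\ge0$, start a process from $x$ at
time $is$. If the event above occurs for it, with heights measured from
$x$, define the {\em successor} of $(x,i)$ to be $(y,i+1)$, where $y$ is
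uniform among the highest vertices of this process at time $(i+1)s$.
Following successors from $(x,0)$ gives the {\em lineage} of $x$. It is
a killed Markov chain with an invariant transition matrix $q$. By
(\ref{mtp}), the column sums of $q$ equal
$$\kappa=\sum_yq(o,y)w(y)\in
\Big[\frac{\theta e^{-J-1}}{4J^2}\,,\,\frac12\Big]\,.$$
Let $N_k$ be the number of vertices whose lineage is at $o$ after $k$
steps. Then $\E N_k=\kappa^k$.

Condition on one lineage being $x_0,\dots,x_k=o$. Any lineage $(y_i)$
counted by $N_k$ has a first index $l\le k$ at which $y_l$ is within
distance $2r$ of $x_l$. Its first $l$ steps use parts of the graphical
representation which are disjoint from those used by $(x_i)$. Let $v$ be
the size of a ball of radius $2r$. Summing over $y_0,\dots,y_l$ bounds
the conditional mean of $N_k$ by $\sum_lv\kappa^l\le2v$. Thus
$\E N_k^2\le2v\kappa^k$, and $\prob(N_k>0)\ge\kappa^k/(2v)$.

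If $N_k>0$, then an infection path leads from a vertex of height at
least $kJ$ at time $0$ to $o$ at time $ks$. By duality,
$U_\lambda(kJ)\ge\kappa^k/(2v)$. For large $k$ this contradicts
(\ref{up}) and (\ref{J0}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{local}.}
We may assume that all the graphs have degree $d$. Let
$\lambda<\lambda_c(G)$. By Corollary \ref{sharp}, there are $t$ and
$\rho<1$ such that $\E|\xi^o_t|<\rho$ on $G$, and hence on $G_n$ for all
large $n$. By submultiplicativity,
\begin{equation}\label{decay}
\E|\xi^o_{kt}|\le\rho^k\quad\hbox{on }G_n\hbox{, for all }k\ge1\,.
\end{equation}
Therefore $\liminf\lambda_c(G_n)\ge\lambda_c(G)$.

Now let $\lambda_c(G)<\lambda<\Lambda$. We must show that
$\lambda_c(G_n)\le\Lambda$ for all large $n$. For the non-unimodular
$G_n$, this follows from Proposition \ref{nonuni}, with $\theta$ equal
to half the survival probability on $G$.

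For the unimodular $G_n$, choose a large $m_1$ with
$e^{4/m_1}\lambda\le\Lambda$. By Lemma \ref{start}, there are $K_1$ and
$s_1$ such that $G_n$ is $(\lambda,m_1,K_1,s_1)$-good for all large $n$.
Fix such an $n$, and apply Proposition \ref{step} repeatedly with
$m_{k+1}=m_k^6$. For every $k$ we find that $G_n$ is
$(\mu_k,m_k,K_k,s_k)$-good, where
$$\mu_k=\lambda\exp\Big(\sum_{i<k}2/m_i\Big)\le\Lambda\,.$$
By (B) and a union bound over a seed, at rate $\Lambda$ the process from
one vertex is alive at time $m_k^5$ with probability at least
$1/(2m_k)$. Hence $\chi(\Lambda)\ge m_k^4/2$ for every $k$, and
Corollary \ref{sharp} gives $\lambda_c(G_n)\le\Lambda$. \qed

\section{Proof of Theorem \ref{finite}}
Write $N=|G_n|$, which tends to infinity. If $\lambda<\lambda_c(G)$,
then (\ref{decay}) holds for large $n$ exactly as before. By additivity,
$\prob(\zeta(G_n)>kt)\le N\rho^k$, and the first claim follows.

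Suppose that $\lambda>\lambda_c(G)$, and put $\Lambda=\lambda$. Choose
$\mu_1\in(\lambda_c(G),\lambda)$ and a large $m_1$ with
$e^{4/m_1}\mu_1\le\lambda$. By Lemma \ref{start}, $G_n$ is
$(\mu_1,m_1,K_1,s_1)$-good for large $n$, with $K_1$ and $s_1$
independent of $n$. Finite transitive graphs are unimodular. We may thus
apply Proposition \ref{step} with $m_{k+1}=m_k^6$, for as long as its
condition on $|V|$ holds.

The resulting times satisfy $s_k\le s_1m_k^{12}$. So there is $k_0$,
independent of $n$, such that $s_k\le\exp(m_k^{1/3})$ for all
$k\ge k_0$. By (\ref{star}), the numbers $K_k$ and $K_k^*$ with
$k\le k_0$ are bounded independently of $n$. For $k\ge k_0$ we have
$K_k^*=K_k$ and $K_{k+1}=2m_k^7K_k$. Hence $K_k^*\le C_1m_k^2$ for all
$k$, with $C_1$ independent of $n$ and $k$.

Let $k$ be the first index with $m_k\ge(\log N)^3$, and write $m=m_k$.
For large $n$ we have $m\le(\log N)^{18}$, the iteration does reach the
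index $k$, and $K_k^*\le m^3$. Apply Proposition \ref{step} one last
time, with $M=\lfloor N/m^9\rfloor$. This is allowed because
$m^6\le M\le\exp(m^{1/3})$ and $m^6MK_k^*\le N$. We find that $G_n$ is
$(\mu,M,K',s')$-good for some $\mu\le\lambda$ and $K'\le N$, with error
$$\eta=\exp(-M/m^3)\le\exp\Big(-\frac N{2(\log N)^{216}}\Big)\,.$$

Since $\eta\ge M^3e^{-M/2}$, we may use (\ref{regen}) at this scale. It
shows that, from any set of at least $K'$ vertices, with probability at
least $1-2\eta$ the process again has size at least $K'$ at some time
which is at least one unit later. Start from the whole vertex set, and
use this $\lceil\eta^{-1/2}\rceil$ times. By the strong Markov property
and monotonicity in the rate,
$$\prob_\lambda\big(\zeta(G_n)\ge\eta^{-1/2}\big)\ge1-4\eta^{1/2}\,.$$
This gives the second claim. \qed

\begin{thebibliography}{MMVY}

\bibitem{AJ} M. Aizenman and P. Jung, On the critical behavior at the
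lower phase transition of the contact process, {\em ALEA} {\bf 3}
(2007), 301--320.

\bibitem{BS} L. Babai and M. Szegedy, Local expansion of symmetrical
graphs, {\em Combin. Probab. Comput.} {\bf 1} (1992), 1--11.

\bibitem{BNP} I. Benjamini, A. Nachmias and Y. Peres, Is the critical
percolation probability local?, {\em Probab. Theory Related Fields}
{\bf 149} (2011), 261--269.

\bibitem{BG} C. Bezuidenhout and G. Grimmett, The critical contact
process dies out, {\em Ann. Probab.} {\bf 18} (1990), 1462--1482.

\bibitem{CMT} D. Contreras, S. Martineau and V. Tassion, Locality of
percolation for graphs with polynomial growth, {\em Electron. Commun.
Probab.} {\bf 28} (2023).

\bibitem{EH} P. Easo and T. Hutchcroft, The critical percolation
probability is local, arXiv:2310.10983.

\bibitem{G} G. Grimmett, {\em Percolation}, 2nd edition, Springer, 1999.

\bibitem{HL} R. Holley and T. M. Liggett, The survival of contact
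processes, {\em Ann. Probab.} {\bf 6} (1978), 198--206.

\bibitem{H1} T. Hutchcroft, Locality of the critical probability for
transitive graphs of exponential growth, {\em Ann. Probab.} {\bf 48}
(2020), 1352--1371.

\bibitem{H2} T. Hutchcroft, Nonuniqueness and mean-field criticality for
percolation on nonunimodular transitive graphs, {\em J. Amer. Math.
Soc.} {\bf 33} (2020), 1101--1165.

\bibitem{LS} S. Lalley and W. Su, Contact processes on random regular
graphs, {\em Ann. Appl. Probab.} {\bf 27} (2017), 2061--2097.

\bibitem{L} T. M. Liggett, {\em Stochastic Interacting Systems: Contact,
Voter and Exclusion Processes}, Springer, 1999.

\bibitem{LP} R. Lyons and Y. Peres, {\em Probability on Trees and
Networks}, Cambridge University Press, 2016.

\bibitem{MT} S. Martineau and V. Tassion, Locality of percolation for
Abelian Cayley graphs, {\em Ann. Probab.} {\bf 45} (2017), 1247--1277.

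\bibitem{M} T. Mountford, A metastable result for the finite
multidimensional contact process, {\em Canad. Math. Bull.} {\bf 36}
(1993), 216--226.

\bibitem{MMVY} T. Mountford, J.-C. Mourrat, D. Valesin and Q. Yao,
Exponential extinction time of the contact process on finite graphs,
{\em Stochastic Process. Appl.} {\bf 126} (2016), 1974--2013.

\bibitem{MV} J.-C. Mourrat and D. Valesin, Phase transition of the
contact process on random regular graphs, {\em Electron. J. Probab.}
{\bf 21} (2016).

\bibitem{SV} B. Schapira and D. Valesin, Extinction time for the contact
process on general graphs, {\em Probab. Theory Related Fields} {\bf 169}
(2017), 871--899.

\bibitem{S1} J. M. Swart, The contact process seen from a typical
infected site, {\em J. Theoret. Probab.} {\bf 22} (2009), 711--740.

\bibitem{S2} J. M. Swart, A simple proof of exponential decay of
subcritical contact processes, {\em Probab. Theory Related Fields}
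{\bf 170} (2018), 1--9.

\bibitem{TN} T. Tran and T. M. Nguyen, Locality of Bernoulli site
percolation on transitive graphs, arXiv:2609.07026.

\end{thebibliography}
\end{document}
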